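\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage,hyperref}
\setlist[enumerate,1]{label={(\alph*)}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\cl}[1]{\langle #1\rangle}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\coker}{coker}
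\DeclareMathOperator{\OGW}{OGW}

\begin{document}

\title[Open mirror symmetry in projective space]{Mirror symmetry for open Gromov--Witten invariants of Lagrangians in projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the open Gromov--Witten invariants of $\RP^n\subset\CP^n$, $n$ odd, with boundary point constraints equal the numerical invariants of the mirror Dirac matrix factorization. This proves the mirror conjecture of Sela and Solomon for projective spaces, in all odd dimensions and all degrees.
We also construct a matrix factorization whose numerical invariants are the open Gromov--Witten invariants of the Chiang Lagrangian in $\CP^3$, which is not a real locus. It comes from a curve on a special quartic of the Dwork pencil.
Both results follow from a formula expressing the invariants of a spherical normed matrix factorization through its Chern character.
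\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Bounding chains entered the counting of holomorphic disks in work of Joyce~\cite{Joyce} and Fukaya~\cite{Fukaya}. Solomon--Tukachinsky~\cite{ST2} and Tukachinsky~\cite{Tuk} made the counts canonical. One classifies bounding chains up to gauge equivalence, singles out the point-like one, and reads off the open Gromov--Witten (OGW) invariants from it.

This procedure is algebraic, so it should be possible to carry it out on the mirror of the Lagrangian. For the real quintic, disk counts were obtained from the mirror object in~\cite{MW,PSW}. The Fano case, where the invariants carry point constraints and include those of Welschinger~\cite{Wel}, has a basic difficulty: $\RP^n$ is the zero object of the Fukaya category of $\CP^n$ over a field of characteristic zero. Sela--Solomon~\cite{SS} proposed to retain the energy filtration on the mirror side. They defined point-like bounding cochains and numerical invariants for spherical \emph{normed} matrix factorizations, and conjectured that the invariants of their Dirac factorization are the OGW invariants of the real locus. They proved this for $\RP^1$ and verified low degrees for $\RP^3$ by computer.

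Here we compute the numerical invariants of every normed Calabi--Yau spherical object at a regular value of the superpotential mirror to $\CP^n$. As a consequence we prove the conjecture for $\RP^n$, for all odd $n$. The formula is not tied to real loci. We use it to prove the same mirror statement for the Chiang Lagrangian, whose invariants were computed in~\cite{HKSSS} and contain nontrivial corrections from bounding chains.

The proof rests on two observations. First, normed matrix factorizations of the mirror superpotential are graded matrix factorizations of the Dwork polynomial, which has an isolated singularity. Second, the quantity that classifies bounding cochains can be rewritten, by Stokes' theorem, as the residue of a Chern--Simons form in which the bounding cochain no longer appears.

\subsection{Setting}

We follow~\cite{ST2,ST3} on the symplectic side. On the mirror side we restate the definitions of~\cite{SS} in notation suited to our argument.

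\subsubsection{Basic notation}
Let $n\ge3$ be odd, and put $N=n+1$ and $m=(n-1)/2$. Let $T$ be the Novikov variable, let $\tau$ be one of $\pm T^{1/N}$, and let $R=\R((\tau))$. Let $s$ be a formal variable. The degrees are $\deg\tau=2$ and $\deg s=1-n=-2m$.

\subsubsection{Open Gromov--Witten invariants}
Normalize the Fubini--Study form $\omega$ so that a line has area $1$. Let $L\subset\CP^n$ be either $\RP^n$ or the Chiang Lagrangian $L_\triangle\subset\CP^3$. Both are relatively spin rational homology spheres to which~\cite{ST2,ST3} apply. Write $\OGW_{\beta,k}$ for the invariant of degree $\beta\in H_2(\CP^n,L)\simeq\Z$ with $k$ boundary point constraints, and set
\[
\lambda^L(s)=\sum_{\beta}\sum_{k\ge0}\OGW_{\beta,k+1}\,T^{\omega(\beta)}\frac{s^k}{k!}.
\]
We have $\omega(\beta)=\beta/2$ for $\RP^n$ and $\omega(\beta)=\beta/4$ for $L_\triangle$.

\subsubsection{Normed matrix factorizations}
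Let $\eps=(-1)^{N/2}$. The mirror of $\CP^n$ is
\[
\cO=R[z_0,\dots,z_n]/(z_0\cdots z_n-\eps T),\qquad W=z_0+\dots+z_n,\qquad \deg z_i=2 .
\]
Signs in the superpotential have been absorbed into the coordinates. Each interior point $\zeta$ of the simplex $\{\zeta_i\ge0,\ \sum\zeta_i=1\}$ defines a valuation with $\nu_\zeta(z_i)=\zeta_i$ and $\nu_\zeta(T)=1$.

Let $w\in\R$. An object $M$ of $\MF(W,w)$ is a graded free $\cO$-module of finite rank with an endomorphism $D$ of degree one such that $D^2=W-w\tau$. It carries valuations $\nu_\zeta$ which $D$ does not decrease. It has a homogeneous orthogonal basis whose valuations are affine in $\zeta$, with values in $\frac1N\Z$ at the vertices. We call $w$ \textbf{regular} if $w\tau$ is not a critical value of $W$, that is, if $w^N\ne\eps N^N$.

The algebra $\End(M)$ has the differential $\delta=[D,\cdot\,]$. It is valued by the infimum over $\zeta$ of the operator valuations. Let $A(M)$ be the span of the homogeneous elements of nonnegative valuation. The object $M$ is \textbf{spherical} if $A(M)/\tau A(M)$ has the cohomology of $S^n$. The category carries Shklyarov's cyclic cocycle $\Theta$, described in Section~\ref{ssec:trace}. The object is \textbf{normed Calabi--Yau} if $\Theta$ induces a perfect pairing on this cohomology.

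\subsubsection{Bounding cochains}
A \textbf{bounding cochain} is an element $b\in\End(M)[[s]]$ of degree one and positive valuation, where $s$ has valuation one, such that
\begin{equation}\label{eq:mc}
\delta b-b^2=c\cdot1,\qquad c\in R[[s]].
\end{equation}
The role of the integral over the Lagrangian is played by a series $\varrho(b)\in R[[s]]$, recalled in Section~\ref{ssec:bc}. The cochain is \textbf{point-like} if $\varrho(b)=s$. For $M$ normed Calabi--Yau and spherical, point-like cochains exist and all have the same $c$. We denote it by $c^M(s)$. Its Taylor coefficients are the \textbf{numerical invariants} of $M$.

\subsubsection{The Dwork polynomial}
Fix signs $\eps_i$ with product $\eps$, and introduce $x_0,\dots,x_n$ by
\[
z_i=\eps_ix_i^N,\qquad\tau=x_0\cdots x_n .
\]
Then $W-w\tau$ becomes
\[
Q=\sum_{i=0}^n\eps_ix_i^N-w\,x_0\cdots x_n .
\]
It is invariant under the group $G$ of diagonal matrices of determinant one whose entries are $N$-th roots of unity. By Lemma~\ref{lm:poly}, every object has a frame in which $D$ is a matrix of polynomials in $x$. In that frame put
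\[
\ch(M)=\frac1{N!}\str\big((dD)^N\big).
\]
This is a multiple of $dx=dx_0\wedge\dots\wedge dx_n$ by a $G$-invariant homogeneous polynomial of degree $Nm$. For regular $w$, let $K(\cdot,\cdot)\in\C[[u]]$ be the higher residue pairing of $Q$, constructed in Section~\ref{ssec:K}. Define numbers $\kappa_k(M)$ by
\[
K\big(\ch(M),\tau^{k+m-1}dx\big)=\kappa_k(M)\,(-u)^{k-1},\qquad k\ge1 .
\]

\subsection{Results}

\subsubsection{General spherical objects}

\begin{thm}[Residue formula]\label{thm:A}
Let $w$ be regular and let $M$ be a normed Calabi--Yau spherical object of $\MF(W,w)$. Then $c=c^M(s)$ is the compositional inverse of
\[
s=\pm\sum_{k\ge1}\kappa_k(M)\,\frac{c^k}{k!\,\tau^{k+m}},
\]
where the sign depends only on $n$.
\end{thm}

The proof occupies Section~\ref{sec:A}. Thus the numerical invariants depend only on the Chern character, and the inverse series depends on it linearly. The sign reflects orientation conventions. Replacing $M$ by its shift $M[1]$ replaces $s$ by $-s$, so we do not track it.

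\subsubsection{The real case}\label{sssec:dirac}
Let $\mathrm{Cl}$ be the real Clifford algebra with anticommuting generators $e_0,\dots,e_n$ and $e_i^2=\eps_i$. The element $e=e_0\cdots e_n$ has square $1$. The module $\mathrm{Cl}/\mathrm{Cl}(e-1)$ has dimension $2^n$, and $e$ acts on it as the parity operator. The \textbf{Dirac factorization} $M_n$ of~\cite{SS} is the object of $\MF(W,0)$ given on this module by
\[
D=\sum_{i=0}^nx_i^{N/2}e_i .
\]
It is spherical and normed Calabi--Yau~\cite[Section 1.2.6]{SS}. Give $\RP^n$ the relative spin structure of~\cite{ST3}, for which $\OGW_{1,2}=2$.

\begin{thm}[Mirror theorem -- real case]\label{thm:B}
For every odd $n\ge3$, and for $M$ one of $M_n$ and $M_n[1]$, we have
\[
c^M(s)=\lambda^{\RP^n}(s).
\]
\end{thm}

The proof is given in Section~\ref{sec:real}. Together with the known case $n=1$, this is the mirror conjecture of~\cite[Section 1.2.7]{SS} for all simplices of odd dimension. For $n=3$ it says that the invariants of the Dirac factorization are twice the Welschinger invariants $1,-1,45,-14589,\dots$ of $\RP^3$.

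\begin{rem}
The conjecture is stated for toric Fano manifolds whose real locus is a rational homology sphere. Simplices are the only polytopes for which~\cite{SS} shows that the invariants are defined, and little room is left for others. Let $v_i$ be the facet normals of a Delzant polytope and let $\Gamma$ be the space of linear relations among them modulo $2$. The above construction generalizes when the Clifford monomials indexed by $\Gamma$ are even and commute, that is, when $\Gamma\subset\Gamma^\perp$. By~\cite{Bat} there is a primitive collection $I$ with $\sum_{i\in I}v_i=0$. Then $I\in\Gamma^\perp$, so the real locus has a nonzero rational class of degree $|I|-1$ by~\cite{CP}. For a rational homology sphere this forces $|I|=n+1$, and the polytope is a simplex.
\end{rem}

\subsubsection{Dimension three}
Take $n=3$ and all $\eps_i=1$. For regular $w$, the quartic $Y_w=\{Q=0\}\subset\CP^3$ is a K3 surface. Orlov's equivalence associates to each $G$-invariant divisor $Z$ on $Y_w$, defined over $\R$, an object $M_Z$ of $\MF(W,w)$. See Section~\ref{ssec:div}.

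For $w=3$, let $C\subset Y_3$ be the closure of the curve given by
\begin{equation}\label{eq:curve}
(z_0,z_1,z_2,z_3)=\tau\cdot\Big(\frac1p,\,-\frac{p^2}{q},\,-\frac{q^2}{p},\,\frac1q\Big),\qquad p+q=1 .
\end{equation}
Give $L_\triangle$ the orientation and spin structure of~\cite{HKSSS}.

\begin{thm}[Mirror theorem -- Chiang Lagrangian]\label{thm:C}
The object $M_C$ of $\MF(W,3)$ is spherical and normed Calabi--Yau. Take $\tau=-T^{1/4}$. Then for $M$ one of $M_C$ and $M_C[1]$,
\[
3\tau+c^M(s)=\lambda^{L_\triangle}(s).
\]
\end{thm}

The values $w=0$ and $w=3$, which count Maslov two disks on the two Lagrangians, are special for a Hodge-theoretic reason.

\begin{thm}[Existence of spherical objects]\label{thm:D}
Let $n=3$ and let $w$ be regular. Then $\MF(W,w)$ contains a normed Calabi--Yau spherical object if and only if $Y_w$ carries a $G$-invariant divisor, defined over $\R$, whose class is not proportional to the hyperplane class.
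\end{thm}

Theorems~\ref{thm:C} and~\ref{thm:D} are proved in Section~\ref{sec:chiang}.

\subsection{Context}

\subsubsection{Related results}
The closest work is~\cite{SS}. From it we take the definition of the invariants and the classification of bounding cochains, which mirrors the classification in~\cite{ST2,Tuk}. Hugtenburg~\cite{Hug} recovers OGW invariants from the Fukaya category in the Calabi--Yau setting. Hirschi--Hugtenburg~\cite{HH} remove the regularity assumptions from the definition of OGW invariants.

The form $\ch(M)$ is the Chern character of Kapustin--Li~\cite{KL} and Polishchuk--Vaintrob~\cite{PV}. The pairing $K$ is due to K.~Saito~\cite{Saito}, and our construction is a simplicial version of the one in~\cite{LLS}. Its relation to cyclic homology of matrix factorizations over a field is studied in~\cite{Sh2}. The transgression in Section~\ref{ssec:trans} uses Quillen's superconnections~\cite{Quillen}. Lemma~\ref{lm:sph} is an analog of the fact that $\mathbb P$-objects become spherical in a one-parameter family~\cite{HT}.

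Producing a superpotential by inverting a period is an idea of Dubrovin~\cite{Dub}. Its connection with the open WDVV equations appears in~\cite{Alm}. Section~\ref{ssec:Aside} runs this connection backwards.

\subsubsection{Scope}
Theorems~\ref{thm:B} and~\ref{thm:C} are equalities of numerical invariants. As in~\cite{SS}, they concern boundary constraints only. We do not construct a mirror functor, and we do not claim that $M_C$ is the image of $L_\triangle$ under one.

\section{Background}

Throughout, $w$ is regular. The \textbf{weight} of a homogeneous function or form in $x$ is its degree divided by $N$. Thus $Q$, $\tau$, $z_i$ and $dx$ have weight one.

\subsection{Polynomial frames}
Let $\Xi$ be the quotient of the group of Laurent monomials in $x$ by the subgroup generated by the $x_i^N/\tau$. It is the character group of the group generated by $G$ and the scalars. The ring $\R[x]$ is $\Xi$-graded, and $Q$ is homogeneous.

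\begin{lm}\label{lm:poly}
Each object $M$ of $\MF(W,w)$ determines a $\Xi$-graded matrix factorization of $Q$ over $\R[x]$, and every such factorization arises in this way. The algebra $A(M)$ is its graded endomorphism complex. The elements of positive valuation are the multiples of $\tau$.
\end{lm}

\begin{proof}
The degree zero part of $\cO$ is the $\Xi$-degree zero part of $\R[x^{\pm1}]$. Extend the valuations by $\nu_\zeta(x_i)=\zeta_i/N$. An affine function of $\zeta$ with vertex values in $\frac1N\Z$ is the valuation of a unique Laurent monomial. Divide each basis vector of $M$ by its monomial. This gives a $\Xi$-homogeneous frame of valuation zero for all $\zeta$, which we call the \emph{polynomial frame}.

Since $\inf_\zeta\nu_\zeta(x^a)=\min_ia_i/N$, a homogeneous endomorphism has nonnegative valuation exactly when its matrix in this frame is polynomial. The valuation is positive exactly when the matrix is divisible by $\tau$. In particular, $D$ is polynomial.

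Conversely, given a $\Xi$-graded factorization, multiply each vector of a homogeneous frame by a Laurent monomial so that its $\Xi$-degree becomes zero. Give it the valuation of that monomial. These vectors form the basis of an object.
\end{proof}

\subsection{The trace}\label{ssec:trace}
Adjoin freely to $\End(M)$ an element $\h$ of degree $-1$ with $\delta\h=1$. The cyclic complex of $\End(M)$ is the quotient of the resulting algebra by graded commutators and by $\End(M)$. It is spanned by the cyclic words $a_l\h\cdots a_1\h$ with $l\ge1$ and $a_i\in\End(M)$. This standard notation absorbs the Koszul signs.

For $1\le j\le n$, let $\xi_j=z_j\partial/\partial z_j$ in the coordinates $z_1,\dots,z_n$, and put
\[
\phi_j=\xi_jW=z_j-z_0,\qquad h_j=\xi_j(D)/\phi_j .
\]
Here $\xi_j$ acts on matrix entries in the orthogonal basis. Differentiating $D^2=W-w\tau$ gives $\delta h_j=1$. On the simplex $\Delta^{n-1}$, with barycentric coordinates $y_1,\dots,y_n$ and differential $d_\Delta$, put
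\begin{equation}\label{eq:H}
h=\sum_jy_jh_j,\qquad H=h\,(1+d_\Delta h)^{-1}.
\end{equation}
Then $(\delta+d_\Delta)H=1$. For a cyclic chain $\gamma$, let $\gamma(H)$ be the result of substituting $H$ for $\h$. With $\vol=\bigwedge_{j=1}^nd\log(z_j/\tau)$, set
\begin{equation}\label{eq:Theta}
\Theta(\gamma)=\sum_{z\in\operatorname{Crit}W}\Res_z\Big(\int_{\Delta^{n-1}}\str\gamma(H)\Big)\vol .
\end{equation}
The residues are Grothendieck residues for $\phi_1,\dots,\phi_n$ at fixed $\tau$.

We take~\eqref{eq:Theta} as the definition of $\Theta$. It is the cocycle of~\cite{Sh,SS}, up to an overall sign. The sum over multi-indices given there results from expanding $H$ and using $\int y_1^{r_1}\cdots y_n^{r_n}=r_1!\cdots r_n!/(n-1+\sum r_j)!$. On words of length one it is the Kapustin--Li trace.

In the variables $x$ we have $\xi_j=(x_j\partial_j-x_0\partial_0)/N$. Passing to the polynomial frame changes $\xi_j(D)$ by the commutator of $D$ with a constant diagonal matrix. So $\phi_jh_j$ is polynomial in that frame.

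\subsection{Bounding cochains}\label{ssec:bc}

\begin{lm}[{\cite[Sections 1.2.4--1.2.6]{SS}}]\label{lm:SS}
\begin{enumerate}
\item The cocycle $\Theta$ is normed. In particular, $\Theta(a\h)\in\R[\tau]$ for $a\in A(M)$.
\item Let $b$ be a bounding cochain. Suppose that $\gamma-\sum_{l\ge1}(b\h)^l/l$ is a sum of words having a scalar entry, and that $\delta\gamma$ is a sum of words having only scalar entries. Then $\Theta(\gamma)$ depends only on $b$. This is the definition of $\varrho(b)$.
\item If $M$ is spherical and normed Calabi--Yau, then $\varrho(b)$ determines the series $c$ in~\eqref{eq:mc}.
\end{enumerate}
\end{lm}

\begin{lm}\label{lm:exist}
A normed Calabi--Yau spherical object has a point-like bounding cochain in $sA(M)[[s]]$.
\end{lm}

\begin{proof}
An even cocycle of $A(M)$ is a scalar plus a coboundary modulo $\tau$. The remainder is $\tau$ times a cocycle of lower degree, and $A(M)$ is bounded below. By induction, every even cocycle is a scalar plus a coboundary.

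Let $\theta\in A(M)$ lift the degree $n$ generator of the cohomology of $A(M)/\tau A(M)$. Applying the above to $\delta\theta/\tau$, we may assume that $\delta\theta$ is a scalar. Put $b_1=\theta$. If $\sum_{i<k}b_is^i$ solves~\eqref{eq:mc} modulo $s^k$, then $\sum_{0<i<k}b_ib_{k-i}$ is an even cocycle. So it equals $\delta b_k$ up to a scalar, and we obtain a bounding cochain $b=\sum_{k\ge1}b_ks^k$.

We have $\varrho(b)=\Theta(\theta\h)s+\cdots\in\R[\tau][[s]]$. The leading coefficient is a nonzero real number by the Calabi--Yau condition. Substitute for $s$ the inverse of this series.
\end{proof}

\subsection{Higher residues}\label{ssec:K}
Put $\phi_0=\tau$. The functions $\phi_0,\dots,\phi_n$ vanish simultaneously only at $0\in\C^N$. For an $N$-form with poles along the $\phi_j$, let $\Res$ be $(2\pi i)^{-N}$ times its integral over a cycle $\{|\phi_j|=\text{const}_j\}$. It vanishes if the form has no pole along one of the $\phi_j$.

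Let $\Delta^n$ have barycentric coordinates $y_0,\dots,y_n$. Let $\cC$ consist of the algebraic forms on $\Delta^n\times\{\phi_0\cdots\phi_n\ne0\}$ whose restriction to the face $y_j=0$ has no pole along $\phi_j$, for every $j$. We write $d$ for the differential in $x$. Put $\oint=\Res\int_{\Delta^n}$ on forms of top degree, and $\oint=0$ on other forms. By Stokes' theorem, $\oint$ vanishes on $d\cC$ and on $d_\Delta\cC$. On $\cC[[u]]$ consider the differentials
\[
d_\pm=d_\Delta+ud\pm dQ\wedge .
\]

There are homogeneous vector fields $V_j$ with poles only along $\phi_j$ and with $V_jQ=1$. For $j\ge1$ take $V_j=\xi_j/\phi_j$. For $j=0$, note that $Nz_i=x_i\partial_iQ+w\tau$. Multiplying these identities shows that $(\eps N^N-w^N)\tau^N$ lies in the Jacobian ideal. This gives $V_0$, depending rationally on $w$.

Let $\iota$ be contraction with $V=\sum y_jV_j$, and let $\iota'=[d_\Delta,\iota]$, which is nilpotent. The operator $[d_-,\iota]=-1+\iota'+u[d,\iota]$ is invertible, so $d_-$ is acyclic. For polynomial $N$-forms $\psi,\psi'$, choose $\eta$ with $d_-\eta=\psi$ and define
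\[
K(\psi,\psi')=\oint\eta\wedge\psi' .
\]
Integration by parts exchanges $d_-$ and $d_+$, and $d_+\psi'=0$. So $K$ does not depend on $\eta$. We extend it $\C[[u]]$-linearly.

\begin{lm}\label{lm:K}
\begin{enumerate}
\item $K(\psi,\psi')=0$ if $\psi=(ud-dQ\wedge)\chi$ or $\psi'=(ud+dQ\wedge)\chi$ for a polynomial form $\chi$.
\item At $u=0$, the value $K(P\,dx,P'dx)$ is the Grothendieck residue of $PP'dx$ with respect to $\partial_0Q,\dots,\partial_nQ$, up to a sign depending only on $n$.
\item If $P,P'$ have weights $i,j$, then $K(P\,dx,P'dx)$ is a constant multiple of $u^{i+j-2m}$. In particular, it vanishes if $i+j<2m$.
\item If $\psi,\psi'$ do not depend on $w$, then $u\,\partial_wK(\psi,\psi')=K(\tau\psi,\psi')-K(\psi,\tau\psi')$.
\end{enumerate}
\end{lm}

\begin{proof}
(a) In the first case take $\eta=\chi$. In the second, integrate by parts to get $\pm\oint\psi\wedge\chi$. In both cases the integrand has degree zero along $\Delta^n$.

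(b) At $u=0$ take $\eta=-\iota(1-\iota')^{-1}(P\,dx)$. Its integral over $\Delta^n$ is $\pm P\det(V_0,\dots,V_n)$. Write $V_j=\phi_j^{-k_j}\sum_ia_{ji}\partial_i$ with $a_{ji}$ polynomial. Then $\sum_ia_{ji}\partial_iQ=\phi_j^{k_j}$, and the claim is the transformation law for residues.

(c) Give $u$ and each $dy_j$ weight one. Then $d_-$ has weight one, so $\eta$ can be taken of weight $i$. The functional $\oint$ lowers weight by $n$, and $i+(j+1)-n=i+j-2m$.

(d) The operator $u\partial_w+\tau$ commutes with $d_-$. So $(u\partial_w+\tau)\eta$ is a primitive of $\tau\psi$.
\end{proof}

\subsection{The open WDVV equations}
Let $\Ob(s,t_0,\dots,t_n)$ be the enhanced superpotential of $L$, where $t_j$ has degree $2-2j$ and records the interior constraint $\Gamma_j=[\omega^j]$. Put $\lambda=\partial_s\Ob$, so that $\lambda|_{t=0}=\lambda^L$. Subscripts denote partial derivatives. The subscript $a\star b$ denotes the derivative in the direction of the big quantum product $\Gamma_a\star\Gamma_b$.

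\begin{lm}[{\cite[Section 1.3.5]{ST3}}, and the degree, unit and divisor axioms of~\cite{ST2,ST3}]\label{lm:wdvv}
The series $\lambda$ is homogeneous of degree $2$, and
\[
\lambda_0=-1,\qquad\lambda_1=T\partial_T\lambda,\qquad\lambda_{a\star b}=\lambda_s\Ob_{ab}-\lambda_a\lambda_b .
\]
\end{lm}

In~\cite{ST3} the quantum product is twisted by the background class of the relative spin structure. We have $w_2(\RP^n)\ne0$ exactly when $N/2$ is odd, and $L_\triangle$ is spin. So in both cases, at $t=0$, we have $\Gamma_1\star\Gamma_j=\Gamma_{j+1}$ for $j<n$ and $\Gamma_1\star\Gamma_n=\eps T\,\Gamma_0$.

\section{Proof of the residue formula}\label{sec:A}

Let $M$ be any object of $\MF(W,w)$, written in its polynomial frame. Put $h_0=V_0(D)$, so that $\delta h_0=1$. From now on, $h$ and $H$ are defined on $\Delta^n$ by~\eqref{eq:H}, with the sum running from $0$ to $n$. The entries of $H$ lie in $\cC$. The face $y_0=0$ is the simplex in~\eqref{eq:Theta}.

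\subsection{Eliminating the bounding cochain}

\begin{lm}\label{lm:lift}
For a cyclic word $\gamma$ with homogeneous entries,
\[
\Theta(\gamma)=\pm\sum_{j\in\Z}\tau^{-j-1}\Res\Big(\int_{y_0=0}\str\gamma(H)\Big)\tau^jdx,
\]
with a sign depending only on $n$.
\end{lm}

\begin{proof}
The coefficient of $\tau^{-j-1}$ in $\Theta(\gamma)$ is the integral of $\Theta(\gamma)\tau^jd\tau/2\pi i$ over a circle. By~\eqref{eq:Theta}, this is an integral over a cycle $\{|\phi_i|=\text{const}_i\}$ in the torus with coordinates $\tau,z_1,\dots,z_n$. The $x$-torus covers this torus with degree $|G|=N^n$, and $d\tau\wedge\vol$ pulls back to $\pm N^ndx$. The two factors cancel.
\end{proof}

Let $C_j=(2j)!/(j!\,(j+1)!)$ be the Catalan numbers.

\begin{prop}\label{prop:stokes}
Let $b$ be a bounding cochain divisible by $s$, with $c$ as in~\eqref{eq:mc}. Then
\[
\varrho(b)=\pm\sum_{k\ge1}C_{k-1}\frac{c^k}{\tau^{k+m}}\oint\str(H^{2k-1})\wedge\tau^{k+m-1}dx .
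\]
\end{prop}

\begin{proof}
The series $f=\sum_{k\ge1}C_{k-1}c^k\h^{2k-1}$ satisfies $f=c\h+f^2\h$. Put
\[
F=1-b\h-f\h,\qquad\gamma=-\log F .
\]
All sums converge $s$-adically. Even powers of $\h$ are closed, so
\[
\delta F=b-b^2\h-c\h=bF-Ff .
\]
Modulo commutators, $\delta\gamma=-F^{-1}\delta F=f-b$. So $\delta\gamma=f$ in the cyclic complex. Moreover, $\gamma$ differs from $\sum(b\h)^l/l$ by words containing $\h\cdot1\cdot\h$. By Lemma~\ref{lm:SS}(b), $\varrho(b)=\Theta(\gamma)$.

Substitution of $H$ for $\h$ carries $\delta$ to $\delta+d_\Delta$. The supertrace vanishes on the image of $\delta$ and on the odd endomorphism $b$. Hence, on $\Delta^n$,
\[
d_\Delta\str\gamma(H)=\str f(H).
\]
Integrate over $\Delta^n$ and apply the $\R[\tau^{\pm1}]$-linear operation $a\mapsto\sum_j\tau^{-j-1}\Res(a\tau^jdx)$. The entries of $b$ have poles only along $\tau$. So for $i\ge1$ the face $y_i=0$ gives a form without pole along $\phi_i$, and contributes zero. By Lemma~\ref{lm:lift}, the face $y_0=0$ contributes $\pm\Theta(\gamma)$. Thus
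\[
\varrho(b)=\pm\sum_{k\ge1}C_{k-1}c^k\sum_j\tau^{-j-1}\oint\str(H^{2k-1})\wedge\tau^jdx .
\]
The part of $H^{2k-1}$ of degree $n$ along $\Delta^n$ is a sum of products of $2k-1+n$ of the $h_i$. Its supertrace has weight $-(k+m)$ in $x$. So only $j=k+m-1$ contributes.
\end{proof}

\subsection{Transgression of the Chern character}\label{ssec:trans}

\begin{prop}\label{prop:trans}
For every polynomial $N$-form $\psi'$,
\[
K(\ch(M),\psi')=\sum_{k\ge1}(-u)^{k-1}\,k!\,C_{k-1}\oint\str(H^{2k-1})\wedge\psi' .
\]
\end{prop}

\begin{proof}
For $v\ge0$ consider the odd operator $\mathbb A=d_\Delta+ud+D+uvH$. Since $[d_\Delta+D,H]=1$, we have
\[
\mathbb A^2=Q+u\Phi,\qquad\Phi=v+dD+uv\,dH+uv^2H^2 .
\]
The identity $[\mathbb A,\mathbb A^2]=0$ gives $[\mathbb A,\Phi]=-dQ$, and hence $[\mathbb A,e^{-\Phi}]=dQ\,e^{-\Phi}$. Also $\partial_v\Phi=[\mathbb A,H]$. Finally, $\str[\mathbb A,a]=(d_\Delta+ud)\str a$ for any matrix of forms $a$. Therefore
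\[
\partial_v\str e^{-\Phi}=-\str\big([\mathbb A,H]e^{-\Phi}\big)=-d_-\str\big(He^{-\Phi}\big).
\]
The coefficient of each power of $u$ in $e^{-\Phi}$ is $e^{-v}$ times a polynomial in $v$. So we may integrate, and obtain
\[
\str e^{-dD}=d_-\int_0^\infty\str\big(He^{-\Phi}\big)\,dv .
\]
Let $\eta$ be the component of total form degree $n$ of the integral. Since $N$ is even, $d_-\eta=\ch(M)$. Only the terms of $\eta$ containing no $dx_i$ survive in $\eta\wedge\psi'$. They come from
\[
\int_0^\infty e^{-v}\str\big(He^{-uv^2H^2}\big)\,dv=\sum_{j\ge0}(-u)^j\frac{(2j)!}{j!}\str H^{2j+1}.
\]
It remains to note that $(2j)!/j!=(j+1)!\,C_j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
Proposition~\ref{prop:trans} gives
\[
\kappa_k(M)=k!\,C_{k-1}\oint\str(H^{2k-1})\wedge\tau^{k+m-1}dx .
\]
Apply Proposition~\ref{prop:stokes} to the cochain of Lemma~\ref{lm:exist}, for which $\varrho(b)=s$. \qed

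\medskip
The linear term of this computation is valid for every object. If $a\in\End(M)$ has degree $-1$ and $\delta a=1$, then $d_\Delta\str(aH)=\str H$. The same use of Stokes' theorem gives
\begin{equation}\label{eq:linear}
\Theta(a\h)=\pm\kappa_1(M)\,\tau^{-m-1}.
\end{equation}

\subsection{A differential equation}
For a polynomial $N$-form $\psi$ of integer weight and a polynomial $P(\tau)$, put $J_\psi(P)=K(\psi,P\,dx)|_{u=1}$. Let $\Lambda=w\tau-\tau\partial_\tau-1$.

\begin{lm}\label{lm:rel}
We have $\eps N^NJ_\psi(\tau^NP)=J_\psi(\Lambda^NP)$ and $\eps N^NJ_\psi(\tau^n)=wJ_\psi(\Lambda^n1)$.
\end{lm}

\begin{proof}
Write $\equiv$ for equality modulo polynomials of the form $(\partial_i+\partial_iQ)a$. By Lemma~\ref{lm:K}(a), these pair to zero with $\psi$ at $u=1$. Take $a=x_i\,z_0\cdots z_{i-1}P(\tau)$. Since $x_i\partial_iQ=Nz_i-w\tau$, we get
\[
N\,z_0\cdots z_i\,P\equiv z_0\cdots z_{i-1}\,\Lambda P .
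\]
Apply this for $i=n,\dots,0$ to obtain the first identity. For $i=n$ the function $a$ is a polynomial even when $P=\tau^{-1}$. Since $\Lambda\tau^{-1}=w$, the second identity follows in the same way.
\end{proof}

Define a formal power series centered at $\ell=w$ by
\[
\sigma^M(\ell)=\sum_{k\ge1}\kappa_k(M)\frac{(\ell-w)^k}{k!}.
\]
Theorem~\ref{thm:A} says that $\tau^ms=\pm\sigma^M(w+c/\tau)$.

\begin{prop}\label{prop:ode}
The series $\sigma=\sigma^M$ satisfies
\begin{equation}\label{eq:ode}
(\ell\partial_\ell+m)^N\sigma=\eps N^N\partial_\ell^N\sigma .
\end{equation}
\end{prop}

\begin{proof}
Let $\Pi(\ell)=J_{\ch(M)}(e^{-(\ell-w)\tau})$. By Lemma~\ref{lm:K}(c), $J_{\ch(M)}(\tau^j)=0$ for $j<m$. So $\sigma^M=\pm\partial_\ell^{m-1}\Pi$. On $e^{-(\ell-w)\tau}$, multiplication by $\tau$ acts as $-\partial_\ell$, and $\Lambda$ acts as $-(\ell\partial_\ell+1)$. Hence Lemma~\ref{lm:rel} gives
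\[
(\ell\partial_\ell+1)^N\Pi=\eps N^N\partial_\ell^N\Pi .
\]
Differentiate $m-1$ times.
\end{proof}

Since $w$ is regular, it is an ordinary point of~\eqref{eq:ode}. So a formal solution at $w$ is determined by its derivatives of order $0,\dots,n$.

\section{The real setting}\label{sec:real}

\subsection{The equation on the symplectic side}\label{ssec:Aside}
Let $L$ be either Lagrangian. Define $w$ by $\lambda^L(0)=w\tau$. The coefficient of $s$ in $\lambda^L$ is nonzero, since $\OGW_{1,2}=2$ for $\RP^n$ and $\OGW_{2,2}=-5/4$ for $L_\triangle$. So we can solve for $s$ as a power series in $\lambda-w\tau$ and $t$, with coefficients in $R$. By homogeneity, at $t=0$ we have
\[
s=\tau^{-m}\sigma^L(\lambda/\tau)
\]
for a real power series $\sigma^L(\ell)$ centered at $w$.

\begin{lm}\label{lm:Aside}
The series $\sigma^L$ satisfies~\eqref{eq:ode}. If $w=0$, its derivative of order $1+N/2$ vanishes at $0$.
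\end{lm}

\begin{proof}
Regard $\mathcal G=\Ob-\lambda s$ as a function of $(\lambda,t)$. The chain rule gives
\[
s_a=-\lambda_a/\lambda_s,\qquad\mathcal G_\lambda=-s,\qquad\mathcal G_{ab}=\Ob_{ab}-\lambda_a\lambda_b/\lambda_s .
\]
So the last equation of Lemma~\ref{lm:wdvv} reads $s_{a\star b}=-\mathcal G_{ab}$. Differentiating in $\lambda$ gives $\partial_\lambda s_{a\star b}=s_{ab}$. Let $\vartheta=T\partial_T$, taken at fixed $\lambda$. The other two equations give $s_0=\partial_\lambda s$ and $s_1=\vartheta s$.

Take $a=1$ and $t=0$. Then $\vartheta s_j=\partial_\lambda s_{j+1}$ for $1\le j<n$, and $\vartheta s_n=\eps T\partial_\lambda^2s$. Since $\vartheta$ and $\partial_\lambda$ commute,
\[
\vartheta^{N-j}s_j=\eps T\,\partial_\lambda^{N-j+1}s,\qquad1\le j\le n .
\]
For $j=1$ this is $\vartheta^Ns=\eps T\partial_\lambda^Ns$. On $\sigma^L$ the operator $\vartheta$ acts as $-(\ell\partial_\ell+m)/N$, so we get~\eqref{eq:ode}.

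For $j=N/2$ the series $s_j$ has degree zero, so it is a function of $\ell$ alone. On such functions $\vartheta$ acts as $-\ell\partial_\ell/N$. If $w=0$, the left side therefore has no constant term. This gives the second claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
By Proposition~\ref{prop:ode} and Lemma~\ref{lm:Aside}, it suffices to compare derivatives of order at most $n$.

Let $L=\RP^n$. A monomial $T^{\beta/2}s^j$ has degree $2$ only if $(m+1)\beta-mj=1$, which forces $j\equiv1\pmod{N/2}$. So $w=0$, and $\sigma^L$ contains only powers $\ell^k$ with $k\equiv1\pmod{N/2}$. For $k\le n$ this leaves $k=1$ and $k=1+N/2$. The second coefficient vanishes by Lemma~\ref{lm:Aside}. Since $\OGW_{1,2}=2$,
\[
\sigma^L=\tfrac12\ell+O(\ell^N).
\]

For the Dirac factorization, $dD$ is a sum of $N$ commuting terms $d(x_i^{N/2})e_i$ of square zero, and $\str(e)=2^n$. Hence
\[
\ch(M_n)=\pm2^n(N/2)^N\tau^mdx=\pm\tfrac12N^N\tau^mdx .
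\]
We have $\partial_iQ=\pm Nx_i^{N-1}$ and $2m=N-2$. So Lemma~\ref{lm:K}(b) gives $\kappa_1(M_n)=\pm\frac12$. Multiplication of $x_0$ by an $N$-th root of unity $\rho$ preserves $Q$, $\cC$ and $\oint$, hence also $K$. On the other hand, it multiplies $K(\tau^mdx,\tau^{k+m-1}dx)$ by $\rho^{k-1}$. So $\kappa_k(M_n)=0$ for $2\le k\le n$.

Thus $\sigma^{M_n}=\pm\sigma^L$, and Theorem~\ref{thm:A} completes the proof. \qed

\section{The Chiang Lagrangian}\label{sec:chiang}

In this section $n=3$, $m=1$ and $\eps_i=1$.

\subsection{The first three coefficients}
The $G$-invariant quartics are spanned by $\tau$ and the $z_i$. Modulo the image of $ud-dQ\wedge$, we have $4z_i\,dx\equiv(w\tau+u)dx$. So for every object $M$ there are numbers $a_0,a_1$ with
\begin{equation}\label{eq:a}
\ch(M)\equiv(a_1\tau+a_0u)\,dx .
\end{equation}

\begin{lm}\label{lm:three}
Let $\mathsf d=256-w^4$. Up to a common sign,
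\[
\kappa_1=\frac{a_1}{\mathsf d},\qquad\kappa_2=\frac{2w^3a_1}{\mathsf d^2}-\frac{a_0}{\mathsf d},\qquad\kappa_3=\frac{6w^3\kappa_2+7w^2\kappa_1}{\mathsf d}.
\]
\end{lm}

\begin{proof}
We have $\Lambda^31=w^3\tau^3-6w^2\tau^2+7w\tau-1$. So Lemma~\ref{lm:rel} gives
\begin{equation}\label{eq:cubic}
\mathsf d\,J_\psi(\tau^3)=J_\psi(-6w^3\tau^2+7w^2\tau-w).
\end{equation}
For $\psi=\ch(M)$ this is the formula for $\kappa_3$.

Put $P_{ij}=K(\tau^idx,\tau^jdx)|_{u=1}$, which vanishes for $i+j<2$. By Lemma~\ref{lm:K}(b), for small $w$ and up to a common sign,
\[
P_{02}=P_{11}=\frac1{(2\pi i)^4}\int_{|x_i|=1}\frac{\tau^3\,dx}{\prod_i(4z_i-w\tau)}=\frac1{256}\sum_{k\ge0}\Big(\frac w4\Big)^{4k}=\frac1{\mathsf d}.
\]
Both sides are rational in $w$, so this holds for all regular $w$. By~\eqref{eq:cubic}, $P_{03}=-6w^3/\mathsf d^2$. By Lemma~\ref{lm:K}(d),
\[
P_{12}=P_{03}+\partial_wP_{02}=-2w^3/\mathsf d^2 .
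\]
Finally, $\kappa_1=a_1P_{11}$ and $\kappa_2=-a_1P_{12}-a_0P_{02}$.
\end{proof}

\subsection{Objects from divisors}\label{ssec:div}
Write $Y=Y_w$, and let $Z$ be a $G$-invariant divisor defined over $\R$. The complex
\[
\bigoplus_{j\ge0}R\Gamma\big(Y,\cO_Y(-Z)(j)\big)
\]
has finitely generated $\Xi$-graded cohomology over $\R[x]/(Q)$. Modulo perfect complexes, it is isomorphic to the cokernel of a $\Xi$-graded matrix factorization~\cite{Eis,Orlov}. Let $M_Z$ be the object given by Lemma~\ref{lm:poly}.

\begin{lm}\label{lm:sph}
If $\kappa_1(M_Z)\ne0$, then $M_Z$ is spherical and normed Calabi--Yau.
\end{lm}

\begin{proof}
Since $Y$ is a Calabi--Yau hypersurface, the above construction is an equivalence from $D^b(Y)$ to the homotopy category of graded matrix factorizations of $Q$~\cite{Orlov}. It commutes with the action of $G$. The group $G$ acts trivially on $H^*(Y,\cO_Y)$, because it fixes $Q$ and $dx$. So $A=A(M_Z)$ has cohomology $\R$ in degrees $0$ and $2$, and none in other degrees.

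Suppose $\tau=\delta\theta'$ with $\theta'\in A$. Applying~\eqref{eq:linear} to $\theta'/\tau$ gives $\Theta(\theta'\h)=\pm\kappa_1\tau^{-1}$, contrary to Lemma~\ref{lm:SS}(a). So $\tau$ spans $H^2(A)$.

By the long exact sequence for multiplication by $\tau$, the cohomology of $A/\tau A$ has a basis $1,\theta$, where $\theta$ has degree $3$ and $\delta\theta=\tau^2$. Applying~\eqref{eq:linear} to $\theta/\tau^2$ gives $\Theta(\theta\h)=\pm\kappa_1\ne0$.
\end{proof}

The matrices of $M_Z$ need not be written down, because $a_0$ and $a_1$ can be computed on the torus. Let $B=\C[x^{\pm1}]$ and $U=\{Q=1,\ \tau\ne0\}\subset\C^4$. For $\mu\in B$ of weight $j\in\{1,2\}$, put
\[
\cl\mu=[\mu\,Q^{-j}\vol]\in H^3(U;\C).
\]
For $g\in GL_k(B[1/Q])$, put $\cs(g)=\frac16[\tr(g^{-1}dg)^3]\in H^3(U;\C)$.

\begin{lm}\label{lm:torus}
\begin{enumerate}
\item If $\mu=x^{\alpha}$ has weight one, then $4\cl{z_i\mu}=w\cl{\tau\mu}+\alpha_i\cl\mu$.
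\item The classes $\cl\tau$ and $\cl{\tau^2}$ are linearly independent.
\item Let $D$ be a factorization of $Q$ over $B$ with blocks $g$ and $Qg^{-1}$. Suppose that $\str(dD)^4/4!=\mu\,d\log\tau\wedge\vol$ with $\mu$ of weight two. Then $\cs(g)=\pm\cl\mu$.
\item For such blocks, $\cs(g)$ depends only on the class of $\coker g$ in the Grothendieck group of $B/(Q)$-modules modulo free modules. The dependence is additive.
\end{enumerate}
\end{lm}

\begin{proof}
(a) The field $x_i\partial_i$ preserves $\vol$. Differentiate its contraction with $\mu\,Q^{-1}\vol$.

(b) The variety $U$ is a finite cover of $\CP^3\setminus(Y\cup\{\tau=0\})$, and both forms come from there. They are regular on $\CP^3\setminus Y$. They are the Griffiths forms with numerators $1$ and $\tau$, and $\tau$ is not in the Jacobian ideal since $P_{11}\ne0$. So their residues are independent primitive classes on $Y$~\cite{Gri}. The curves $Y\cap\{x_i=0\}$ are irreducible hyperplane sections. Hence primitive classes inject into $H^2(Y\setminus\{\tau=0\})$.

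(c) With $\varphi=g^{-1}dg$, we have $d(Qg^{-1})\wedge dg=dQ\wedge\varphi-Q\varphi^2$. Squaring and taking traces gives
\[
\str(dD)^4=\pm4Q\,dQ\wedge\tr\varphi^3 .
\]
Contract with $\frac14\sum x_i\partial_i$ and restrict to $U$.

(d) The form $\tr(g^{-1}dg)^3$ represents a primitive class on the general linear group. So $\cs$ is a homomorphism on $K_1(B[1/Q])$. It vanishes on $1\times1$ matrices, hence on $Q$ and on $K_1(B)=B^\times$. Now use the localization sequence $K_1(B)\to K_1(B[1/Q])\to G_0(B/(Q))$, in which $[g]$ maps to $[\coker g]$.
\end{proof}

We have $dx=\pm\frac{\tau}{64}\,d\log\tau\wedge\vol$. Moreover, the relation used in~\eqref{eq:a} is part (a) for $\mu=\tau$. So for a block $g$ of $M$,
\begin{equation}\label{eq:csa}
\cs(g)=\pm\tfrac1{64}\big(a_1\cl{\tau^2}+a_0\cl\tau\big).
\end{equation}

\subsection{The Chern character of the curve}

\begin{prop}\label{prop:curve}
For $M_C$ we have $(a_1,a_0)=\pm(140,4)$.
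\end{prop}

\begin{proof}
Use the monomial coordinates $\tau,p,q,r$ defined by
\[
z_0=\frac\tau p,\qquad z_1=-\frac{\tau p^2}{qr},\qquad z_2=-\frac{\tau q^2r}{p},\qquad z_3=\frac\tau q .
\]
For $w=3$, expanding shows that $Q=f_1g_1+f_2g_2$, where
\begin{align*}
f_1&=1-p-q,&g_1&=\tau\Big(\frac1p+\frac1q+\frac pq+\frac qp-1\Big),\\
f_2&=1-r,&g_2&=\tau\Big(\frac{q^2}p-\frac{p^2}{qr}\Big).
\end{align*}
The curve~\eqref{eq:curve} is $f_1=f_2=0$. Its ideal in $B/(Q)$ is the cokernel of $\left(\begin{smallmatrix}f_1&-g_2\\f_2&g_1\end{smallmatrix}\right)$. By Lemma~\ref{lm:torus}(d), we may compute the left side of~\eqref{eq:csa} from this Koszul factorization.

For it, $\str(dD)^4/4!=\pm\,df_1\wedge dg_1\wedge df_2\wedge dg_2$. The Jacobian in the logarithms of $\tau,p,q,r$ is, up to sign,
\[
\mu=3\tau^2\Big(\frac{p^2}q+p+pq\Big)-3\tau z_2\Big(1+\frac pq+\frac{p^2}q\Big).
\]
In terms of the weight one monomials $\mu_1=\tau^2z_3/z_0^2$, $\mu_2=\tau z_3/z_0$ and $\mu_3=\tau^2/z_0$,
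\[
\mu=3\big(\tau\mu_1+\tau\mu_3+z_1z_2-\tau z_2-z_2\mu_2-z_2\mu_1\big).
\]
The exponents of $\mu_1,\mu_2,\mu_3$ in $x$ are $(-6,2,2,6)$, $(-3,1,1,5)$ and $(-2,2,2,2)$. Apply Lemma~\ref{lm:torus}(a) to each $\mu_k$ for two values of $i$, and eliminate $\cl{\mu_k}$. This gives
\begin{align*}
3\cl{\tau\mu_1}&=3\cl{z_2\mu_1}+\cl{\tau\mu_2},\\
3\cl{\tau\mu_2}&=3\cl{z_2\mu_2}+\cl{\tau z_3},\\
3\cl{\tau\mu_3}&=2\cl{\tau\mu_2}+2\cl{\tau^2}.
\end{align*}
Applied to $z_2$ and to $\tau$, the same lemma gives
\[
4\cl{z_1z_2}=3\cl{\tau z_2},\qquad4\cl{\tau z_i}=3\cl{\tau^2}+\cl\tau .
\]
On substituting, the terms $\cl{\tau\mu_2}$ cancel, and we are left with
\[
\cl\mu=2\cl{\tau^2}+\tfrac14\cl{\tau z_2}=\tfrac1{16}\big(35\cl{\tau^2}+\cl\tau\big).
\]
Compare with~\eqref{eq:csa}, using parts (b) and (c) of Lemma~\ref{lm:torus}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
For $w=3$ we have $\mathsf d=175$. Lemma~\ref{lm:three} and Proposition~\ref{prop:curve} give
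\[
(\kappa_1,\kappa_2,\kappa_3)=\pm\Big(\frac45,\ \frac{28}{125},\ \frac{1548}{3125}\Big).
\]
By Lemma~\ref{lm:sph}, $M_C$ is spherical and normed Calabi--Yau.

On the symplectic side, by~\cite[Table 1]{HKSSS},
\[
\OGW_{1,1}=-3,\qquad\OGW_{2,2}=-\frac54,\qquad\OGW_{3,3}=\frac7{16},\qquad\OGW_{4,4}=\frac34 .
\]
With $\tau=-T^{1/4}$, we therefore have $\lambda^{L_\triangle}=\tau\,\ell(\tau s)$ for a series $\ell$ with
\[
\ell(0)=3,\qquad\ell'(0)=-\frac54,\qquad\ell''(0)=-\frac7{16},\qquad\ell'''(0)=\frac34 .
\]
Its inverse is $\sigma^{L_\triangle}$, whose first three derivatives at $3$ are
\[
\frac1{\ell'}=-\frac45,\qquad-\frac{\ell''}{(\ell')^3}=-\frac{28}{125},\qquad\frac{3(\ell'')^2-\ell'\ell'''}{(\ell')^5}=-\frac{1548}{3125}.
\]
So $\sigma^{L_\triangle}$ and $\pm\sigma^{M_C}$ agree through order three. By Lemma~\ref{lm:Aside} and Proposition~\ref{prop:ode}, both solve the fourth order equation~\eqref{eq:ode}. Hence they are equal, and Theorem~\ref{thm:A} completes the proof. \qed

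\subsection{Proof of Theorem~\ref{thm:D}}
Let $M$ be any object, with block $g$. The cokernel of $g$ is a $G$-equivariant vector bundle $E$ on $Y$, defined over $\R$. We claim that $\kappa_1(M)\ne0$ if and only if the primitive part of $c_1(E)$ is nonzero.

Rescale the frame by monomials so that $g$ becomes a matrix of functions on $\CP^3\setminus\{\tau=0\}$. This does not change $\cs(g)$. The class $\cs(g)$ is a nonzero multiple of the degree three part of the odd Chern character of $g$. The Chern character commutes with boundary maps, and the normal bundle of $Y\setminus\{\tau=0\}$ is trivial. So the residue of $\cs(g)$ is a nonzero multiple of the restriction of $c_1(E)$.

By~\eqref{eq:csa} and the proof of Lemma~\ref{lm:torus}(b), the primitive part of $c_1(E)$ is thus a nonzero multiple of the residue of $a_1\cl{\tau^2}+a_0\cl\tau$. If $a_1\ne0$, this class is nonzero. If $a_1=0$, it is of type $(2,0)$ as well as $(1,1)$, so it vanishes. The claim follows from Lemma~\ref{lm:three}.

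If $M$ is spherical and normed Calabi--Yau, then $\kappa_1(M)\ne0$, because the series in Theorem~\ref{thm:A} is invertible. A real $\Xi$-homogeneous rational section of $\det E$ then gives the required divisor.

Conversely, let $Z$ be such a divisor. For $M=M_Z$ we have $c_1(E)=\pm[Z]$ modulo the hyperplane class. So $\kappa_1(M_Z)\ne0$, and Lemma~\ref{lm:sph} applies. \qed

\end{document}
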